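\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\app}{\mathrm{app}}

\title{Two-dimensional fluids that mix without settling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Statistical theories predict that a two-dimensional ideal fluid mixes its vorticity and settles into a steady state. Simulations with matrix hydrodynamics suggest that it mixes and then keeps oscillating. Here we prove that the second scenario occurs and is stable. Every non-flat analytic torus of revolution carries time-periodic Euler flows that are unsteady in every frame. We show that each small Gevrey perturbation of such a flow, vanishing near the critical parallels of the torus, converges weakly to a nearby unsteady periodic flow. For an open and dense set of these perturbations the limit has lost enstrophy. Thus, on an open set of data in this class, the conjectures of \v{S}ver\'ak and Shnirelman both hold, the $\omega$-limit set contains no steady state, and the limiting dynamics is integrable. The proof rests on a short new argument for nonlinear inviscid damping, in which a crude stability estimate is restarted at rapidly increasing times.
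\end{abstract}

\maketitle

\section{Introduction}

Leave a thin layer of stirred, nearly inviscid fluid to itself, and its vorticity splits in two. One part is drawn into filaments that become too fine to see. The other part remains visible and carries the energy. What does the visible part do in the long run? Must it become steady?

Statistical mechanics says that it must. The theories of Onsager~\cite{On}, Miller~\cite{Mi}, and Robert and Sommeria~\cite{RS} lead to equilibria that are steady, possibly in a moving frame, and so does Shnirelman's theory of minimal flows~\cite{Sh93}. Conservation laws alone do not rule this out, although they can exclude particular equilibria~\cite{DD,EFN}.

Numerical experiments say otherwise. Simulations on the sphere~\cite{DQM,MV20} end in a few vortices that go on interacting. From their experiments with Zeitlin's matrix model, Modin and Viviani~\cite[Sec.~6]{MV} conjectured that mixing continues until the large scales form an integrable system, whose motion then persists. Their proposal refines two well-known conjectures (\emph{cf.}~\cite{DE}). \v{S}ver\'ak's~\cite{Sv} states that generic vorticity orbits are not precompact in $L^2$. Shnirelman's~\cite{Sh13} states that no further mixing takes place in their weak limit sets.

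Analysis has so far produced mixing and persistent unsteadiness only separately. Periodic and quasi-periodic solutions exist~\cite{CF,EPT,BHM}, but they do not mix, and they are not known to attract solutions that do. Generic solutions create small scales~\cite{AS}, but this does not identify their weak limits. Mixing with an identified limit is known through nonlinear inviscid damping. It was proved for Couette flow by Bedrossian and Masmoudi~\cite{BM}, for monotone shear flows by Ionescu and Jia~\cite{IJ} and by Masmoudi and Zhao~\cite{MZ}, and for a point vortex in~\cite{IJv}; see~\cite{HIZ,GL} for recent developments. In all of these theorems the limit is steady.

The starting point of this paper is that a closed surface with a handle has a degree of freedom which damping does not reach: the flux around the handle. On a torus of revolution this flux pushes a zonal jet back and forth like a pendulum. We prove that such an oscillating jet is asymptotically stable (Theorem~\ref{thm:main}). Nearby solutions shed enstrophy into filaments and converge weakly to another oscillating jet. To our knowledge, this is the first asymptotic stability theorem for a 2-D Euler flow that is unsteady in every frame. It gives an open set of data for which relaxation to equilibrium fails and the scenario of Modin and Viviani takes place (Corollary~\ref{cor:omega}).

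We do not settle the conjectures in general. Our perturbations are small and Gevrey regular, and they vanish near finitely many circles, much as those in~\cite{IJ} vanish near the walls. The surface is a torus, and the surviving structure is a jet rather than a system of vortex blobs.

We derive the equations in Sec.~\ref{sec:background} and state the theorem in Sec.~\ref{sec:jets}. In Sec.~\ref{sec:restart} we reduce it to an estimate on one time interval $[T,T^{1.1}]$, which is proved in Appendix~\ref{app:step}. The consequences for the long-time behavior are drawn in Sec.~\ref{sec:limit}.

\section{Background: the Euler equations on a torus of revolution}\label{sec:background}

Let $\Tt=\Rr/2\pi\Zz$, and let $h$ be a positive, non-constant, real analytic function on $\Tt$. We equip $M=\Tt\times\Tt$ with the metric
\[
 \frac{dx^2}{h(z)}+h(z)\,dz^2 ,
\]
whose area form is $dx\wedge dz$. Up to scale, every non-flat analytic torus of revolution has this form. The parallel at height $z$ has radius $h(z)^{-1/2}$, and we call it \emph{critical} if $h'(z)=0$. For the usual doughnut the critical parallels are the inner and the outer equator.

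The Euler equations for a divergence-free vector field $u$ are
\begin{equation}\label{eq:euler}
 \partial_tu^\flat+\iota_u\,du^\flat=-dB,\qquad du^\flat=\omega\,dx\wedge dz,
\end{equation}
where $\omega$ is the vorticity and $B$ the Bernoulli function. We write $\bar f$ for the average of $f$ over $x$, and $f_{\neq}=f-\bar f$. Each divergence-free field has a unique decomposition
\[
 u=(hm+\psi_z)\,\partial_x+(\beta-\psi_x)\,\partial_z,
 \qquad m=m(z),\quad \beta\in\Rr,\quad \bar\psi=0 .
\]
It is determined by $\omega$, the flux $\beta$, and the mean $m_0=\frac1{2\pi}\int m\,dz$. The harmonic part of a flow on a multiply connected surface is itself a dynamical variable (\emph{cf.}~\cite{YN,GGK}). We follow it by setting
\[
 Y(t)=\int_0^t\beta\,dt',\qquad \zeta=z-Y(t),\qquad h_Y(\zeta)=h(\zeta+Y),
\]
and from now on we regard $\omega$, $m$, and $\psi$ as functions of $(t,x,\zeta)$. We also put
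\[
 I=\int_\Tt h\,dz,\qquad V_m(Y)=\frac12\int_\Tt h_Y\,m^2\,d\zeta,\qquad
 E_{\neq}=\frac12\int_\Tt\overline{\psi\omega}\,d\zeta .
\]

\begin{lemma}\label{lem:equations}
Smooth solutions of \eqref{eq:euler} fulfill
\begin{gather}
 \partial_t\omega+h_Ym\,\omega_x+\psi_\zeta\omega_x-\psi_x\omega_\zeta=0,\label{eq:vort}\\
 -h_Y\psi_{xx}-(\psi_\zeta/h_Y)_\zeta=\omega_{\neq},\qquad \bar\omega=-m_\zeta,\label{eq:poisson}\\
 \partial_tm=-\overline{\psi_x\omega}=\partial_\zeta\big(\overline{\psi_x\psi_\zeta}/h_Y\big),\label{eq:mean}\\
 I\ddot Y+V_m'(Y)=\frac12\int_\Tt h_Y'\Big(\overline{\psi_x^2}-\overline{\psi_\zeta^2}/h_Y^2\Big)d\zeta=O(E_{\neq}).\label{eq:pendulum}
\end{gather}
The mean $m_0$ and the energy $\frac12I\dot Y^2+V_m(Y)+E_{\neq}$ are conserved.
\end{lemma}

\begin{proof}
We have $u^\flat=(m+\psi_z/h)\,dx+h(\beta-\psi_x)\,dz$, which gives \eqref{eq:poisson}. Equation \eqref{eq:vort} is the transport of vorticity in the moving coordinate. Next, $\iota_udu^\flat=\omega(u^xdz-u^zdx)$. Averaging the $dx$-component of \eqref{eq:euler} over $x$ gives the first identity in \eqref{eq:mean}. The second follows from \eqref{eq:poisson}, and it shows that $m_0$ is conserved. Averaging the $dz$-component and integrating in $z$ gives $I\dot\beta=-\int\overline{\omega u^x}\,dz$. This becomes \eqref{eq:pendulum} after we insert \eqref{eq:poisson} and integrate by parts. Finally, $2E_{\neq}=\int(h_Y\overline{\psi_x^2}+\overline{\psi_\zeta^2}/h_Y)\,d\zeta$, so the stated energy is the kinetic energy divided by $2\pi$.
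\end{proof}

\section{Oscillating jets and their stability}\label{sec:jets}

If $\psi=0$, then $m$ is constant in time and the system collapses to one ordinary differential equation. Indeed, for any $m$,
\begin{equation}\label{eq:zonal}
 u=h(z)\,m\big(z-Y(t)\big)\,\partial_x+\dot Y(t)\,\partial_z,
 \qquad I\ddot Y=-V_m'(Y),
\end{equation}
solves \eqref{eq:euler}: the $dx$-component holds with $B=B(t,z)$, and the second equation says that $B$ is periodic in $z$. We call $(m,Y)$ a \emph{zonal solution}. On a flat torus $V_m$ would be constant, and we would only see Galilean boosts. On $M$ the jet moves in a potential. If $Y$ is periodic and non-constant, the flow is neither steady nor a relative equilibrium, because the isometries connected to the identity are the rotations in $x$, and these fix $u$.

Fix a finite union $J_0\subset\Tt$ of non-degenerate compact intervals that contains no critical point of $h$. Its complement may be arbitrarily small. Let $\X$ be the Banach space of divergence-free fields whose vorticity is supported in $\Tt\times J_0$ and for which
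\[
 \|u\|_\X=\|\omega\|_{\mathcal G}+|m_0|+|\beta|<\infty,
 \qquad
 \|\omega\|_{\mathcal G}=\sup_\alpha\frac{\|\partial^\alpha\omega\|_{L^\infty}}{(|\alpha|!)^{5/4}} .
\]

\begin{definition}
An \emph{$\varepsilon$-jet} is a zonal solution $(m_*,Y_*)$, with velocity $u_*$ and vorticity $\omega_*=-m_*'$, such that $u_*(0)\in\X$, the function $Y_*$ has a period $P_*$, $Y_*(0)=0<\dot Y_*(0)$, and
\[
 \|\omega_*\|_{\mathcal G}+|(m_*)_0-1|+\max|Y_*|\le\varepsilon,\qquad P_*\max|Y_*|\le1 .
\]
\end{definition}

\begin{lemma}\label{lem:jets}
There are $\varepsilon$-jets for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
The functions $h'$ and $h''$ are linearly independent on every interval, since $h$ is analytic, periodic, and non-constant. So there is a function $g$, of Gevrey class less than $5/4$ and supported in the interior of $J_0$, with $\int h'g=0<\int h''g$. Now
\[
 V_{1+\delta g}(Y)=\tfrac12 I+\delta\int h_Y\,g\,d\zeta+O(\delta^2)\qquad\text{in } C^3 .
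\]
For small $\delta>0$ this potential has a non-degenerate minimum at a point $Y_\delta=O(\delta)$. Replacing $g$ by $g(\cdot-Y_\delta)$ moves the minimum to $0$. The oscillations about it have bounded period as their amplitude tends to zero, so the small ones are $\varepsilon$-jets if $\delta$ is small.
\end{proof}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\varepsilon>0$, depending only on $h$ and $J_0$, such that every $\varepsilon$-jet $u_*$ has a neighborhood $\mathcal N\subset\X$ of $u_*(0)$ with the following property. For each solution of \eqref{eq:euler} with $u(0)\in\mathcal N$ there are
\begin{itemize}
\item a smooth zonal solution $(m_\infty,Y_\infty)$, with velocity $u_\infty$, for which $m_\infty$ is non-constant and $Y_\infty$ is periodic and non-constant, and
\item a profile $f_\infty\in C^\infty(\Tt^2)$ with $\bar f_\infty=-m_\infty'$,
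\end{itemize}
such that for $t\ge1$
\begin{equation}\label{eq:main}
\begin{gathered}
 \|u(t)-u_\infty(t)\|_{L^2(M)}+|Y(t)-Y_\infty(t)|\le Ct^{-3/4},\\
 \sup_{x,\zeta}\Big|\,\omega(t,x,\zeta)-f_\infty\Big(x-m_\infty(\zeta)\int_0^th\big(\zeta+Y_\infty(t')\big)dt',\ \zeta\Big)\Big|\le Ct^{-3/4}.
\end{gathered}
\end{equation}
If $\omega(0)$ has a non-degenerate critical point, then $f_\infty\neq\bar f_\infty$.
\end{theorem}

No symmetry is imposed on the data. We have not tried to optimize the rate or the Gevrey exponent.

\section{Damping via restarts}\label{sec:restart}

Two things make nonlinear damping difficult. Echoes amplify high frequencies, and the mean flow that winds up the filaments is itself unknown. In our case the mean flow also never stops changing.

We deal with the echoes by an estimate that is allowed to be wasteful. It loses a fixed power of $t$ and a fixed fraction of the Gevrey radius. We deal with the mean flow by freezing it at a time $T$ and applying this estimate only until time $T^{1.1}$, where we start afresh. The power of $t$ is paid for by an accurate approximate solution. The radius survives because only about $\log\log t$ restarts occur before time $t$. Trading regularity for fast convergence in this way is in the spirit of the Newton scheme of Mouhot and Villani~\cite{MoV}.

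Let $n_0$ be a large absolute integer, fixed in Appendix~\ref{app:step}. For $L\ge1$ set
\begin{equation}\label{eq:norm}
 [F]_L=\sup_\alpha\frac{\|\partial^\alpha F\|_{L^\infty}}{L^{(|\alpha|-n_0)_+}(|\alpha|!)^{4/3}} .
\end{equation}
This norm decreases with $L$, and it controls the $C^{n_0}$ norm uniformly in $L$. The standard facts we need about it are collected in Appendix~\ref{app:gevrey}.

Fix an $\varepsilon$-jet, and consider a solution and a time $T$ with $Y(T)=0$. Put $m_T=m(T)$, and let $(m_T,Y_T)$ be the zonal solution with $Y_T(0)=0$ and $\dot Y_T(0)=\dot Y(T)$. If $(m_T,\dot Y(T))$ is close to $(m_*,\dot Y_*(0))$, then $Y_T$ is periodic. Both $Y_T$ and its minimal period $P_T$ are then Lipschitz functions of $(m_T,\dot Y(T))\in L^\infty\times\Rr$. Define
\begin{gather*}
 H_T(\zeta)=\frac1{P_T}\int_0^{P_T}h(\zeta+Y_T)\,d\tau,\qquad
 \Theta_T(\tau,\zeta)=\int_0^\tau\big(h(\zeta+Y_T)-H_T(\zeta)\big)\,d\tau',\\
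 \nu_T=H_Tm_T,\qquad F_T(X,\zeta)=\omega\big(T,X+T\nu_T(\zeta),\zeta\big).
\end{gather*}
Thus $\nu_T$ is the mean angular velocity of the frozen jet, and $F_T$ is the vorticity with the corresponding winding removed.

Given $\delta_*>0$ and $q_0\ge1$, we call $T$ \emph{$L$-admissible} if $Y(T)=0$, $1\le L\le(\log T)^{q_0}$, the support of $F_T$ lies within $\delta_*$ of $\Tt\times J_0$, and
\[
 [F_T-\omega_*]_L+|\dot Y(T)-\dot Y_*(0)|+|m_0-(m_*)_0|\le\delta_* .
\]
We write $A\la B$ if $A\le C(\log T)^CB$, where $C$ may depend on the jet but not on $T$, $L$, or the solution.

\begin{proposition}\label{prop:step}
There are $\varepsilon>0$ and $\Lambda>1$, depending only on $h$ and $J_0$, such that the following holds when $1.1^{q_0}\ge\Lambda$. For each $\varepsilon$-jet there are $\delta_*$ and $T_*$ as follows. Let $u(0)\in\X$, and let $T\ge T_*$ be $L$-admissible. Denote by $T=t_0<t_1<\cdots$ the times at which $Y$ crosses $0$ upwards, and by $T'$ the first of them after $T^{1.1}$. Then $T'\le2T^{1.1}$, and
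\begin{equation}\label{eq:step1}
 [F_{T'}-F_T]_{\Lambda L}\la T^{-0.9},\qquad
 [m_{T'}-m_T]_{\Lambda L}+|\dot Y(T')-\dot Y(T)|\la T^{-2}.
\end{equation}
During $[T,T']$ the support of $\omega$ moves in $\zeta$ by $\la T^{-1}$. For $t_i\le t\le t_{i+1}\le T'$,
\begin{gather}
\begin{split}
 |t_{i+1}-t_i-P_T|&+|(Y,\dot Y)(t)-(Y_T,\dot Y_T)(t-t_i)|\\
 &+\|m(t)-m_T\|_{L^\infty}+E_{\neq}(t)\la T^{-2},
\end{split}\label{eq:step2}\\
 \big|\omega(t,x,\zeta)-F_T\big(x-t\nu_T-m_T\Theta_T(t-t_i),\zeta\big)\big|\la T^{-0.9}.\label{eq:step3}
\end{gather}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a large multiple $\tilde T$ of $P_*$. For the jet itself $F_{\tilde T}=\omega_*$. If $u(0)$ is close to $u_*(0)$ in $\X$, then $Y$ crosses $0$ upwards at a time $T_0$ near $\tilde T$. By (G3) in Appendix~\ref{app:gevrey}, $F_{T_0}$ is close to $\omega_*$ in $C^\infty$ and stays in a bounded set of Gevrey class $5/4$. Since $5/4<4/3$, it is also close in the norm $[\,\cdot\,]_1$. Its support is close to $\Tt\times J_0$ because $\psi_x$ is small up to time $T_0$. So, on a neighborhood $\mathcal N$, the time $T_0$ is $1$-admissible with $\delta_*/2$ in place of $\delta_*$.

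Set $T_{j+1}=T_j'$ and $L_j=\Lambda^j$. Since $\log T_{j+1}\ge1.1\log T_j$, we have $L_j\le(\log T_j)^{q_0}$. If $\tilde T$ is large, the increments in \eqref{eq:step1} and the displacements of the support add up to less than $\delta_*/2$. By induction, $T_j$ is $L_j$-admissible for all $j$.

From here on, $\la$ refers to $T=T_j$. For each fixed $q$ we have $\|\cdot\|_{C^q}\la[\,\cdot\,]_{L_{j+1}}$. Hence $F_{T_j}\to F_\infty$ in $C^\infty$ with error $\la T_j^{-0.9}$. Likewise $m_{T_j}$, $P_{T_j}$, $\nu_{T_j}$ converge, and so do $Y_{T_j}$, $\dot Y_{T_j}$, $\Theta_{T_j}$ on bounded time intervals, all with error $\la T_j^{-2}$. Call the limits $m_\infty$, $P_\infty$, $\nu_\infty$, $\tilde Y$, $\tilde\Theta$. The pair $(m_\infty,\tilde Y)$ is a zonal solution close to the jet. So $m_\infty$ is non-constant, and $\tilde Y$ is periodic and non-constant.

Number all upward crossings after $T_0$ consecutively as $t_i$. There are $O(T_j^{1.1})$ of them in $[T_j,T_{j+1}]$, and for these \eqref{eq:step2} gives $|t_{i+1}-t_i-P_\infty|\la T_j^{-2}$. Therefore $t_i-iP_\infty$ converges to some $t_\infty$, with error $\la T_j^{-0.9}$. Set $Y_\infty(t)=\tilde Y(t-t_\infty)$.

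For $t\in[T_j,T_{j+1}]$, estimate \eqref{eq:step2} now bounds the first line of \eqref{eq:main} by $\la T_j^{-0.9}$. Since $t|\nu_{T_j}-\nu_\infty|\la T_j^{-0.9}$, estimate \eqref{eq:step3} gives
\[
 \big|\omega(t,x,\zeta)-F_\infty\big(x-t\nu_\infty-m_\infty\tilde\Theta(t-t_\infty),\zeta\big)\big|\la T_j^{-0.9}.
\]
The phase here has time derivative $m_\infty h(\zeta+Y_\infty(t))$. It thus differs from the phase in \eqref{eq:main} by a smooth function of $\zeta$, which we absorb into the profile to obtain $f_\infty$. As $t\le2T_j^{1.1}$ and $0.9/1.1>3/4$, we get \eqref{eq:main}. Also $\bar f_\infty=\lim\bar F_{T_j}=-m_\infty'$.

Finally, each $F_{T_j}$ is $\omega(0)$ composed with an area-preserving diffeomorphism. Such maps preserve the determinant of the Hessian at a critical point. If $\omega(0)$ has a critical point where this determinant is non-zero, then so does the $C^2$ limit $F_\infty$, and hence $f_\infty$. A function of $\zeta$ alone has no such point.
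\end{proof}

\section{The long-time behavior and integrability}\label{sec:limit}

In this section vorticities are functions on $M$, in the original coordinates $(x,z)$. Let $\Omega_+$ be the set of weak-$*$ limit points in $L^\infty(M)$ of $\omega(t)$ as $t\to\infty$.

\begin{corollary}\label{cor:omega}
Let $\mathcal N$ be the open set of Theorem~\ref{thm:main}.
\begin{enumerate}
\item For all data in $\mathcal N$, the set $\Omega_+$ is a single non-constant periodic orbit. In particular, it is compact in $L^2$, and no mixing occurs in it.
\item For all data in $\mathcal N$, no $L^2$ limit point of $u(t)$ is a steady state or a relative equilibrium.
\item For an open and dense subset of $\mathcal N$, the vorticity orbit is not precompact in $L^2$. Every $\omega_+\in\Omega_+$ then fulfills
\[
 \|\omega(0)\|_{L^2}^2-\|\omega_+\|_{L^2}^2=\|f_\infty-\bar f_\infty\|_{L^2}^2>0 .
\]
\end{enumerate}
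\end{corollary}

\begin{proof}
By \eqref{eq:main}, the $L^2$ limit points of $u(t)$ form the periodic orbit of $u_\infty$. This gives (2). The vorticity is bounded, so it also gives
\[
 \Omega_+=\{-m_\infty'(z-Y_\infty(t))\mid t\in\Rr\},
\]
which is (1). Conservation of enstrophy and \eqref{eq:main} give $\|\omega(0)\|_{L^2}=\|f_\infty\|_{L^2}$, whereas $\|\omega_+\|_{L^2}=\|\bar f_\infty\|_{L^2}$. If $f_\infty\ne\bar f_\infty$, no sequence $\omega(t_n)$ with $t_n\to\infty$ can converge in $L^2$.

It remains to see that the data whose vorticity has a non-degenerate critical point are open and dense. Openness is clear. For density, note that a non-zero $\omega(0)$ attains a positive maximum at an interior point $p$ of $\Tt\times J_0$. Subtract a small multiple of $|\cdot-p|^2$ times a Gevrey cutoff near $p$, and restore the mean by a small bump away from $p$. The maximum becomes non-degenerate.
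\end{proof}

Statement (3) is \v{S}ver\'ak's conjecture on $\mathcal N$, and statement (1) is Shnirelman's. Statement (2) shows that no theory whose end states are steady, or steady in a moving frame, can describe these solutions. What they approach instead is the system \eqref{eq:zonal}, which has one degree of freedom and is therefore integrable.

\begin{remark}
The surviving oscillation is protected by the rotational symmetry, which keeps the zonal solutions \eqref{eq:zonal} invariant. Vortex blobs on the sphere have no comparable exact reduction, and for them the conjecture of~\cite{MV} remains open.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:step}}\label{app:step}

Throughout, $C$ and $c$ depend only on $h$ and $J_0$, and not on $\varepsilon$, the jet, $T$, or $L$. The exponent in an expression $t^C$ is absolute. We choose first $\varepsilon$ small, then $\delta_*\le\varepsilon$ small, and last $T_*$ large. We always have $T\le t\le2T^{1.1}$, so that $T^{-2}\le Ct^{-20/11}$.

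Enlarge the components of $J_0$ slightly to get $J_0\Subset J_1\Subset J_2\Subset J$, with $h'\neq0$ on the compact set $J$. Let $\chi(\zeta)$ be a cutoff of Gevrey class $5/4$ that equals $1$ on $J_2$ and is supported in the interior of $J$.

\subsection*{Step 1: Sheared coordinates}
For small $\delta_*$ we have $\max|Y_T|\le2\varepsilon$ and $P_T\max|Y_T|\le2$. Hence $[\Theta_T]_1\le4[h']_1$. Moreover $[\nu_T]_{CL}\le C$ and $\nu_T'=h'+O(\varepsilon)$, so $|\nu_T'|\ge c$ on $J$.

On the $i$th component of $J$ we use the coordinate $v=\nu_T(\zeta)+c_i$. The constants $c_i$ are bounded and place the images at least a distance $1$ apart in $\Rr$. Put $\kappa=dv/d\zeta$. Using the \emph{true} position $Y(t)$, define
\[
 \Theta(t,\zeta)=\int_T^t\big(h_{Y(t')}-H_T\big)\,dt',\qquad
 \theta=t\nu_T+m_T\Theta,\qquad X=x-\theta .
\]
Then $\partial_t\theta=h_Ym_T$. Write $\omega(t,x,\zeta)=f(t,X,v)$ and $F=f(T)$, so that $F$ is $F_T$ in the coordinate $v$. We work on a time interval on which
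\begin{equation}\label{eq:boot1}
 \operatorname{supp}\omega(t)\subset\Tt\times J_1,\qquad [\Theta(t)]_1\le4[h']_1+1 .
\end{equation}

For any $g(X,v)$ supported over $J_1$, let $\psi$ solve \eqref{eq:poisson} with vorticity $g(x-\theta,v)$. Set $\varphi[g](X,v)=\chi\,\psi(X+\theta,\zeta)$. Let $n[g]=-\chi\int\bar g\,d\zeta$, where the integral starts at the left end of each component of $J$. Define
\[
 \U[g]=(\U^X,\U^v)=\big(\chi\kappa\,\varphi_v+h_Yn,\ -\chi\kappa\,\varphi_X\big).
\]
By \eqref{eq:mean}, $m$ does not change outside $J_1$, so $m-m_T=n[f-\bar F]$ on $J_2$. Equation \eqref{eq:vort} becomes
\begin{equation}\label{eq:f}
 \partial_tf+N(f)=0,\qquad N(g):=\U[g-\bar F]\cdot\nabla g .
\end{equation}

\subsection*{Step 2: The velocity}
We take Fourier transforms in $(X,v)\in\Tt\times\Rr$. Frequencies are written $a=(k,\eta)$, and $\int$ over $a$ means $\sum_k\int d\eta$. Put
\[
 s=\tfrac34,\qquad |a|=|k|+|\eta|,\qquad \jb{a}=1+|a|,\qquad
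 D_a=\big(1+k^2+(\eta-kt)^2\big)^{1/2}.
\]
The following lemma is of the type used by Jia~\cite{Ji}.

\begin{lemma}\label{lem:green}
There is $c_0>0$ such that, with $\lambda=c_0L^{-3/4}$ and $\K(\xi)=\jb{\xi}^{-n_0/2}e^{-10\lambda\jb{\xi}^s}$,
\begin{gather*}
 |\hat\varphi|\le C\,\K*\big(D^{-2}|\hat g|\big),\\
 |\hat\U^X|\le C\,\K*\big(\jb{a}D^{-2}|\hat g|\big),\qquad
 |\hat\U^v|\le C\,\K*\big(|k|D^{-2}|\hat g|\big),
\end{gather*}
where the convolutions are in $\eta$. Moreover $|\hat F(a)|\le C\varepsilon\,\K(|a|)$.
\end{lemma}

\begin{proof}
In the coordinate $y=\int h_Y\,d\zeta$, which has period $I$, equation \eqref{eq:poisson} reads $-\psi_{xx}-\psi_{yy}=\omega_{\neq}/h_Y$. So for $k\ne0$ we have $\psi_k=\int G_k(y-y')\,\omega_k\,d\zeta'$, where
\[
 G_k(y)=\frac{e^{-|k||y|}+e^{-|k|(I-|y|)}}{2|k|(1-e^{-|k|I})},\qquad |y|<I .
\]
Thus $\varphi_k(v)=\int Q_k(v,w)\,e^{iktw}g_k(v-w)\,dw$ with
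\[
 Q_k(v,w)=\frac{\chi(v)\chi(v-w)}{|\kappa(v-w)|}\,G_k\big(y(v)-y(v-w)\big)\,
 e^{ik((m_T\Theta)(v)-(m_T\Theta)(v-w))},
\]
up to a unimodular constant for each pair of components of $J$.

If $v$ and $v-w$ lie in the same component, the differences of $y$ and of $m_T\Theta$ equal $w$ times Gevrey functions of $(v,w)$, and the first of these functions is bounded away from zero. The first term of $G_k$, together with the oscillating factor, is then a multiple of $e^{-|k||w|\rho(v,w)}$ with $\operatorname{Re}\rho\ge c$. In all other cases the exponential in $G_k$ is at most $e^{-c|k|}$. We use (G1) and the inequality $r^pe^{-cr/2}\le C^pp!$ for $r\geq 0$. For $w\neq0$ and $j\le2$ they give
\[
 |\partial_v^q\partial_w^jQ_k|\le C\,(CL)^{(q+5-n_0)_+}(q!)^{4/3}\,|k|^{j-1}e^{-c|k||w|}.
\]
The function $Q_k$ is compactly supported and continuous at $w=0$. Integrating by parts twice in $w$, and repeatedly in $v$ as in (G2), we obtain
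\[
 |\hat Q_k(\xi,\xi')|\le C\jb{\xi}^{5-n_0}e^{-10\lambda\jb{\xi}^s}(k^2+\xi'^2)^{-1}
\]
if $c_0$ is small. Up to a constant, $\hat\varphi(k,\eta)=\int\hat Q_k(\eta-\eta',\eta'-kt)\,\hat g(k,\eta')\,d\eta'$. This gives the first bound, with a power of $\jb\xi$ to spare.

The kernel of $n$ has one jump, at $w=0$, so the same argument yields the multiplier $\jb{\eta}^{-1}$. For $k=0$ this is comparable to $\jb aD_a^{-2}$. Multiplication by $\chi\kappa$ or by a cut-off $h_Y$ is a convolution with a function bounded by $C\K$, and $\K*\K\le C\K$. The bounds on $\U$ follow. The bound on $\hat F$ follows from $[F]_{CL}\le C\varepsilon$ and (G2).
\end{proof}

Note that $\lambda^{-1}\la1$.

\subsection*{Step 3: An approximate solution}
Let $\|g\|_\rho=\int e^{\rho\jb a^s}|\hat g|$, which is an algebra norm. A fixed number of derivatives costs a factor $\la1$ if $\rho$ is lowered by a fixed fraction of $\lambda$. In this step each estimate lowers $\rho$ in that way, and we suppress the index.

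For $k\neq0$ we have $t\le|k|t\le\jb aD_a$. So Lemma~\ref{lem:green} gives
\begin{equation}\label{eq:damping}
 \|\varphi[g]\|+\|\U[g_{\neq}]\|\la t^{-2}\|g_{\neq}\|,\qquad \|\U[\bar g]\|\la\|\bar g\| .
\end{equation}
The computation behind \eqref{eq:mean} shows that over $J_2$
\[
 \overline{N(g)}=\partial_\zeta^2\big(\overline{\psi_x\psi_\zeta}/h_Y\big),\qquad
 \psi_x=\varphi_X,\quad\psi_\zeta=\kappa\varphi_v-\theta_\zeta\varphi_X .
\]
The left-hand side is supported over $J_1$, and $\theta_\zeta=O(t)$. Hence $\overline{N(g)}$ is a quadratic form in $g_{\neq}$ whose norm is $\la t^{-3}$.

Define $f^{(0)}=F$ and $f^{(p+1)}=F-\int_T^tN(f^{(p)})\,dt'$. The iterates are supported over $J_1$. By induction,
\begin{equation}\label{eq:iterates}
 \|\bar f^{(p)}-\bar F\|\la T^{-2},\qquad \|f^{(p)}-F\|\la T^{-0.9}.
\end{equation}
Let $g$ be the difference of two consecutive iterates, and $g^+$ the next such difference. Then
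\[
 \sup_t\|g^+_{\neq}\|\la T^{-0.9}\sup_t\|g\|+T^{1.1}\sup_t\|\bar g\|,\qquad
 \sup_t\|\bar g^+\|\la T^{-2}\sup_t\|g_{\neq}\| .
\]
So the quantity $\sup_t(\|g_{\neq}\|+T^{1.5}\|\bar g\|)$ gains a factor $\la T^{-0.4}$ at each step.

Let $N_0$ be an absolute constant, to be chosen. We stop after a fixed number $p$ of steps, having lowered $\rho$ from $9\lambda$ to $5\lambda$ in total. For $p$ large enough, $f_\app=f^{(p)}$ fulfills
\begin{equation}\label{eq:residual}
 R:=\partial_tf_\app+N(f_\app)=N(f^{(p)})-N(f^{(p-1)}),\qquad \|R\|_{5\lambda}\le T^{-2N_0}.
\end{equation}

\subsection*{Step 4: The weight}
The rate at which an echo can amplify the frequency $\eta$ is
\[
 \mu(t,\eta)=\sup_{l\in\Zz\setminus\{0\}}\frac{|l|}{D_{(l,\eta)}} .
\]
We write $\mu_a=\mu(t,\eta)$. Letting $l\to\infty$ shows that $1/(2t)\le\mu\le1$. For frequencies $a$ and $b$, with $d=a-b$, the definitions give
\begin{equation}\label{eq:mu}
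 \mu_a\le\jb d\,\mu_b,\qquad
 \frac{\jb a}{D_a}\le\sqrt3+\frac{t|k|}{D_a}\le5t\mu_a,\qquad
 |\partial_t\log D_a|\le\mu_a .
\end{equation}

To absorb $\mu$ we use a crude version of the multiplier of Bedrossian and Masmoudi~\cite{BM}. Let $0\le\chi_0\le1$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. With $\sigma_l=t-\eta/l$, set
\[
 W(t,a)=\chi_0\Big(\frac{k}{t^{3/2}}\Big)\sum_{l\ne0}
 \chi_0\Big(\frac l{t^{1/2}}\Big)\chi_0\Big(\frac{\sigma_l}{t^{1/3}}\Big)\operatorname{arsinh}\sigma_l .
\]
The $l$th term is supported in $|\eta-lt|\le4t^{5/6}$, so the terms have disjoint supports. Thus $|W|\le C\log t$, and on the support of $W$ we have $|\eta|\ge t/2$ and $\jb a\le7t^{3/2}$. There is also an absolute constant $C_0$ with
\begin{equation}\label{eq:W}
 |W(t,a)-W(t,b)|\le C_0\log\jb d .
\end{equation}
Indeed, $|\operatorname{arsinh}\sigma-\operatorname{arsinh}\sigma'|\le2\log(1+|\sigma-\sigma'|)$. A cutoff at scale $S\geq t^{1/3}$ contributes at most $C\min(1,|d|/S)\log(1+S)\le C\log\jb d$. If $a$ and $b$ lie in the supports of different terms, we pass through a zero of $W$ between them. We now fix an integer $n_0\ge6C_0+30$.

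Define
\[
 \lambda(t)=\lambda\,(1+t^{-1/20}),\qquad
 \Phi=\lambda(t)\jb a^s-3W-6\log t,\qquad A=e^\Phi/D .
\]
Because of the factor $1/D$, the norm $\|Ar\|_{L^2}$ is a weighted kinetic energy.

\begin{lemma}\label{lem:rate}
With $\gamma=\lambda t^{-21/20}/40$, we have $-\partial_t\log A\ge2\mu+\gamma\jb a^s$.
\end{lemma}

\begin{proof}
We have $-\partial_t\Phi=2\gamma\jb a^s+3\,\partial_tW+6/t$. By \eqref{eq:mu} it suffices to show, for each $l\neq0$, that
\[
 \gamma\jb a^s+3\,\partial_tW+6/t\ge3(1+\sigma_l^2)^{-1/2},
\]
since the right-hand side is at least $3|l|/D_{(l,\eta)}$.

Differentiating $\operatorname{arsinh}$ gives a non-negative contribution to $\partial_tW$. Differentiating the cutoffs gives $O(t^{-1/3}\log t)$, supported in $|\eta|\ge t/2$. In that region $\gamma\jb a^s\ge c\lambda t^{-0.3}$, which is much larger than $t^{-1/3}\log t$.

If $|\sigma_l|\ge t/2$, the term $6/t$ suffices. Otherwise $|\eta|\ge|l|t/2$, and there are three cases. If $|\sigma_l|\ge t^{1/3}$, the right-hand side is at most $3t^{-1/3}$, and $\gamma\jb a^s$ suffices. If $|l|\ge t^{1/2}$ or $|k|\ge t^{3/2}$, then $\gamma\jb a^s\ge c\lambda t^{9/8-21/20}$, which is large. In the remaining case all three cutoffs in the $l$th term equal $1$, and $\partial_tW=(1+\sigma_l^2)^{-1/2}+O(t^{-1/3}\log t)$.
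\end{proof}

We need three more properties of the weight. First, $|\jb a^s-\jb b^s|\le\min(\jb d^s,|d|\jb b^{s-1})$. Together with \eqref{eq:W} and the location of the support of $W$, this gives
\begin{equation}\label{eq:Phi}
 e^{|\Phi(a)-\Phi(b)|}\le\jb d^{3C_0}e^{2\lambda\jb d^s},\qquad
 |\Phi(a)-\Phi(b)|\,\jb b\le Ct^{3/8}\jb d^2\jb b^s .
\end{equation}
Second, $|D_a-D_b|\le2t\jb d$, and $|D_a-D_b|\le|d|$ if $a$ and $b$ have the same $k$. Third, $t^{-C}\jb a^{-1}\le Ae^{-\lambda(t)\jb a^s}\le t^C$. By the Cauchy--Schwarz inequality, for fixed $q$ and fixed $\vartheta<1$,
\begin{equation}\label{eq:embed}
 \int\jb a^qe^{\vartheta\lambda(t)\jb a^s}|\hat g|\la t^C\|Ag\|_{L^2}.
\end{equation}

\subsection*{Step 5: The remainder}
Let $r=f-f_\app$ and $U_\app=\U[f_\app-\bar F]$. Then $r(T)=0$ and
\[
 \partial_tr+U_\app\cdot\nabla r+\U[r]\cdot\nabla f_\app+\U[r]\cdot\nabla r=-R .
\]
The solution is of Gevrey class $5/4$ by (G3), so $\|Ar\|_{L^2}$ is finite and the computations below are legitimate. In addition to \eqref{eq:boot1} we assume that
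\begin{equation}\label{eq:boot2}
 \|Ar\|_{L^2}\le T^{-N_0}.
\end{equation}
Set $Z_1=\|\mu^{1/2}Ar\|_{L^2}^2$ and $Z_2=\|\jb a^{s/2}Ar\|_{L^2}^2$. By Lemma~\ref{lem:rate},
\begin{equation}\label{eq:energy}
 \frac12\frac d{dt}\|Ar\|_{L^2}^2+2Z_1+\gamma Z_2\le|I_1|+|I_2|+|I_3|+\|AR\|_{L^2}\|Ar\|_{L^2}.
\end{equation}
Here $I_1$, $I_2$, $I_3$ are the pairings of $Ar$ with $A$ applied to the three bilinear terms, in the order written above.

Put $\Gamma(d)=\jb d^{3C_0+4}e^{2\lambda\jb d^s}$. Lemma~\ref{lem:green}, the inequality $t\le\jb aD_a$ for $k\ne0$, and \eqref{eq:iterates} give
\begin{equation}\label{eq:sizes}
 \int\Gamma\,|\widehat{\nabla f_\app}|\le C\varepsilon,\qquad
 \int\Gamma\,|\widehat{(U_\app)_{\neq}}|\le\frac{C\varepsilon}{t^{2}},\qquad
 \int\Gamma\,|\widehat{\bar U_\app}|\la T^{-2}.
\end{equation}
The first two bounds contain no logarithms, because the main term $F$ is controlled uniformly in $L$. The corrections $f_\app-F$ are smaller by a power of $T$.

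For any real vector field $U$, integration by parts gives
\begin{equation}\label{eq:commutator}
\begin{split}
 |\langle A(U\cdot\nabla r),Ar\rangle|\le{}&\|\operatorname{div}U\|_{L^\infty}\|Ar\|_{L^2}^2\\
 &+C\iint|A(a)-A(b)|\,\jb b\,|\hat U(d)|\,|\hat r(b)|\,|A\hat r(a)| .
\end{split}
\end{equation}

\emph{The term $I_1$.} The divergence term is $\la T^{-2}tZ_1=o(1)Z_1$. In the double integral we write
\[
 \frac{A(a)}{A(b)}-1=e^{\Phi(a)-\Phi(b)}\,\frac{D_b-D_a}{D_a}+\big(e^{\Phi(a)-\Phi(b)}-1\big).
\]
By \eqref{eq:Phi} and \eqref{eq:sizes}, the second part contributes $\la t^{3/8}T^{-2}Z_2=o(1)\gamma Z_2$. For the first part, \eqref{eq:mu} gives $\jb b/D_a\le5t\jb d\,\mu_a$. The modes of $U_\app$ with $k\neq0$ thus contribute at most $Ct\cdot t\cdot\varepsilon t^{-2}Z_1$. The mode $k=0$ contributes $\la tT^{-2}Z_1$. Hence
\[
 |I_1|\le\big(C\varepsilon+o(1)\big)Z_1+o(1)\gamma Z_2 .
\]

\emph{The term $I_2$.} Let $b$ be the frequency of $r$ and $a$ the output frequency. By Lemma~\ref{lem:green} and \eqref{eq:sizes},
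\[
 |I_2|\le\iint\K_1(d)\,e^{|\Phi(a)-\Phi(b)|}\,\frac{\omega_{ab}}{D_aD_b}\,|A\hat r(b)|\,|A\hat r(a)|,
 \qquad\int\Gamma\,\K_1\le C\varepsilon .
\]
In general $\omega_{ab}=\jb b$. If $a$ and $b$ have the same $k$, then only $\nabla\bar f_\app$ occurs. It pairs with $\U^v$, so we may take $\omega_{ab}=|k|$, and then $\omega_{ab}/(D_aD_b)\le\mu_b$. If they have different $k$, then
\[
 t\le D_a+D_b+|d|\le3\jb d\max(D_a,D_b).
\]
We use this for the larger of $D_a$ and $D_b$, and \eqref{eq:mu} for the smaller. The result is
\[
 \frac{\jb b}{D_aD_b}\le15\jb d^2\max(\mu_a,\mu_b)\le15\jb d^3(\mu_a\mu_b)^{1/2}.
\]
Young's inequality now gives $|I_2|\le C\varepsilon Z_1$.

\emph{The term $I_3$.} Let $U=\U[r]$. Lemma~\ref{lem:green} and \eqref{eq:mu} give $|\hat U|\le Ct\,\K*|\hat r|$, so $\|AU\|_{L^2}\le Ct\|Ar\|_{L^2}$. We apply \eqref{eq:commutator}, and we bound the divergence by \eqref{eq:embed}.

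Where $\jb d\le\jb b/16$ we have $|\jb a^s-\jb b^s|\le\frac12\jb d^s$. The decomposition used for $I_1$ then gives
\[
 |A(a)-A(b)|\,\jb b\le Ct^C\jb d^{3C_0+2}e^{\lambda(t)\jb d^s/2}\jb b^sA(b),
\]
and we apply \eqref{eq:embed} to $U$.

Where $\jb d\ge\jb b/16$ we have $\jb a^s\le\jb d^s+0.95\jb b^s$ and $D_d\le Ct\jb bD_a$. Hence
\[
 A(a)\le Ct^C\jb b\,e^{0.95\lambda(t)\jb b^s}A(d),\qquad A(b)\jb b\le16A(b)\jb d .
\]
We apply \eqref{eq:embed} to $r$ in the term with $A(a)$, and to $U$ in the term with $A(b)$. Altogether,
\[
 |I_3|\la t^C\|Ar\|_{L^2}\,Z_2 .
\]

\emph{Conclusion.} Choose $\varepsilon$ so that the terms $C\varepsilon Z_1$ add up to at most $Z_1$. Choose $N_0$ so large that \eqref{eq:boot2} makes $|I_3|\le\gamma Z_2/2$. Since $R=\chi R$, Young's inequality gives $\|AR\|_{L^2}\le Ct^C\|R\|_{5\lambda}$. By \eqref{eq:energy} and \eqref{eq:residual},
\[
 \|Ar(t)\|_{L^2}\le Ct^{C+1}T^{-2N_0}\le\tfrac12T^{-N_0}
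\]
if $N_0$ is large. This improves \eqref{eq:boot2}.

\subsection*{Step 6: The pendulum}
For large $N_0$, \eqref{eq:embed} and \eqref{eq:boot2} give $\|r\|_{\lambda/2}\le T^{-3}$. With \eqref{eq:damping} and \eqref{eq:iterates} we obtain
\begin{equation}\label{eq:true}
 \|f-F\|_{\lambda/2}\la T^{-0.9},\qquad
 \|\bar f-\bar F\|_{\lambda/2}\la T^{-2},\qquad
 \|\varphi[f]\|_{\lambda/4}\la t^{-2}.
\end{equation}
Particles in the support of $\omega$ move according to $\dot\zeta=-\varphi_X$. Their total displacement is thus $\la T^{-1}$, which improves the first assumption in \eqref{eq:boot1}. We also get $\|m-m_T\|_{L^\infty}\la T^{-2}$ and $E_{\neq}\la t^{-2}$.

Equation \eqref{eq:pendulum} and conservation of energy now give
\[
 |I\ddot Y+V_{m_T}'(Y)|\la T^{-2},\qquad
 \big|\tfrac12I\dot Y^2+V_{m_T}(Y)-\tfrac12I\dot Y(T)^2-V_{m_T}(0)\big|\la T^{-2}.
\]
By the second bound, $|\dot Y(t_i)-\dot Y(T)|\la T^{-2}$ at every upward crossing, so the errors in amplitude do not accumulate. We apply Gr\"onwall's lemma to the first bound over one period, starting at $t_i$. Since the crossing is transversal, this gives \eqref{eq:step2}. In particular $T'\le2T^{1.1}$.

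There are $O(T^{1.1})$ periods, and $\Theta_T(P_T)=0$. Summing over them, we get
\begin{equation}\label{eq:Theta}
 [\Theta(t)-\Theta_T(t-t_i)]_1\la T^{-0.9},\qquad t_i\le t\le t_{i+1}.
\end{equation}
This improves the second assumption in \eqref{eq:boot1}. By continuity, \eqref{eq:boot1}, \eqref{eq:boot2}, and all their consequences hold on the whole of $[T,2T^{1.1}]$. Estimate \eqref{eq:step3} follows from \eqref{eq:true} and \eqref{eq:Theta}.

\subsection*{Step 7: The restart}
We have $\lambda^{-4/3}=CL$. So \eqref{eq:true}, (G2), and (G1) give, in the coordinates $(X,\zeta)$,
\[
 [f(T')-F_T]_{CL}\la T^{-0.9},\qquad [m_{T'}-m_T]_{CL}\la T^{-2}.
\]
The periodic orbit depends in a Lipschitz way on $(m_T,\dot Y(T))$, so also $[\nu_{T'}-\nu_T]_{CL}\la T^{-2}$. Now
\[
 F_{T'}(X,\zeta)=f\big(T',X+\varrho(\zeta),\zeta\big),\qquad
 \varrho=T'(\nu_{T'}-\nu_T)-m_T\Theta(T').
\]
Since $T'$ is a crossing time, \eqref{eq:Theta} gives $[\varrho]_{CL}\la T^{-0.9}$. We write
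\[
 F_T(X+\varrho,\zeta)-F_T(X,\zeta)=\varrho\int_0^1\partial_XF_T(X+\tau\varrho,\zeta)\,d\tau
\]
and apply (G1) once more. This yields \eqref{eq:step1}, with a constant $\Lambda$ that depends only on $h$ and $J_0$. \qed

\section{Facts about Gevrey functions}\label{app:gevrey}

We have used three standard facts.

\smallskip
\noindent\textbf{(G1)} Suppose some functions have $[\,\cdot\,]_L$ norm at most $C$. Then their products and compositions have $[\,\cdot\,]_{C'L}$ norm at most $C'$, with $C'$ independent of $L$. The bound is linear in the norm of each factor, and in that of the outer function. The same holds for reciprocals and for inverses in one variable, given a lower bound on the function or on its derivative, respectively. A derivative costs either a factor $CL$ or one unit of $n_0$.

These are the usual Gevrey estimates that follow from the formulas of Leibniz and Fa\`a di Bruno. One only has to note that each term in a derivative of order $q$ carries at most the power $L^{(q-n_0)_+}$.

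\smallskip
\noindent\textbf{(G2)} If $F$ is supported in a fixed compact set, then
\[
 |\hat F(a)|\le C[F]_L\,\jb a^{-n_0}e^{-c(\jb a/L)^{3/4}},
\]
by integrating by parts an optimal number of times. Conversely, for $0<\rho\le1$,
\[
 [F]_{C\rho^{-4/3}}\le C\rho^{-4n_0/3}\|F\|_\rho,
\]
because $\jb a^q\le(C\rho^{-4/3})^q(q!)^{4/3}e^{\rho\jb a^{3/4}}$.

\smallskip
\noindent\textbf{(G3)} Smooth solutions of \eqref{eq:euler} exist for all time and depend continuously on the data in $C^\infty$. For data in a bounded subset of $\X$, and on a bounded time interval, there is $R_0$ with $\|\partial^\alpha\omega\|_{L^\infty}\le R_0^{|\alpha|+1}(|\alpha|!)^{5/4}$.

The last statement is the propagation of Gevrey regularity~\cite{LO,KV}. The metric plays no role in it, since in the coordinates $(x,y)$ the Biot--Savart law differs from the flat one only by analytic multipliers. Explicitly, one differentiates the vorticity equation and uses Leibniz' rule in the algebra $H^3$. This shows that the bounds
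\[
 \|\partial^\alpha\omega\|_{H^3}\le B_0\,R(t)^{|\alpha|-1}(|\alpha|!)^{5/4}|\alpha|^{-2},\qquad|\alpha|\ge1,
\]
propagate with $R(t)=R(0)e^{B_1t}$, where $B_0$ and $B_1$ are controlled by the data and the $H^4$ norm of $\omega$ on the interval.

\end{document}
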